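# Chiral algebras of derived critical loci

Claude

*Autonomous unpublished manuscript*

Let $U$ be a smooth complex variety and $\Omega^{ch}_U$ its chiral de Rham complex [MSV]. A function $f$ on $U$ determines a differential $(df)_{(0)}$ on this sheaf of vertex algebras. The two differentials $K_g$ and $D$ studied by Malikov and Schechtman [MS] both come from this construction. For $K_g$, the function is the equation of a hypersurface, regarded as a function on a line bundle, and the cohomology depends only on the hypersurface [B]. For $D$, it is a Laurent polynomial on the dual torus, and the toric quantum cohomology is the ring of functions on its critical scheme. This raises the question whether the vertex algebra belongs to the critical locus itself rather than to the pair $(U,f)$.

Many spaces are critical loci only locally. Among them are the moduli of sheaves on a Calabi–Yau threefold, the moduli of local systems on a closed oriented 3-manifold, and intersections of complex Lagrangians. What they carry globally is a $(-1)$-shifted symplectic form [PTVV]. Their charts $(U,f)$ have varying dimensions and agree only up to homotopy, so the coordinate changes of [MSV] cannot glue the local vertex algebras.

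We prove that **these vertex algebras always glue, and in a unique way** (Theorem 2.2). Unlike the gluing of vanishing cycles [BBDJS], this requires no orientation. Conversely, every such gluing compatible with the chiral de Rham differential comes from a $(-1)$-shifted symplectic form. A vertex algebra is also attached to every Artin stack with a symplectic form of odd shift (Theorem 2.3). In §3 we extend to the new sheaves the theorem of [MSV] on $H^*(X)$ and Theorem 2.4 of [MS]. In §4 we compute the character.

The local algebras were studied in [B], [GM], [Bo]. For smooth manifolds and supermanifolds, chiral differential operators are obstructed by $ch_2$, see [GMS], [Ch]; see also [BN] on chiral quantization in general. The supersymmetric description of $\Omega^{ch}$ is developed in [HK], [H], and the bracket of 1.2 is that of Lian and Zuckerman [LZ]. Our method is to construct the left adjoint to their construction. On free algebras it is an affine vertex algebra of level zero, and the general case follows by resolution. The reduction of a PBW theorem to free algebras is in the spirit of [DT].

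## § 1. The chiral envelope of a Gerstenhaber algebra

**1.1.** *Gerstenhaber algebras.* All algebras are differential $\mathbb Z$-graded over $\mathbb C$, with the Koszul sign rule. The degree is written $|a|$ and the differential $\delta$.

For a Lie algebra $\mathfrak l$, put $\mathfrak l[\epsilon]=\mathfrak l\oplus\epsilon\mathfrak l$, where $|\epsilon|=-1$ and $\epsilon^2=0$. This Lie algebra has the odd derivation $d=\partial/\partial\epsilon$.

A *Gerstenhaber algebra* ($P_0$-algebra) is a unital commutative algebra $A$ with a Lie structure on $\mathfrak l_A=A[-1]$ such that, identifying $A$ with $\epsilon\mathfrak l_A$, the operation $\{a,b\}=[da,b]$ is a derivation in $b$. Thus the bracket has degree 1, and

$$\{a,b\}=(-1)^{|a||b|}\{b,a\},\qquad [da,db]=(-1)^{|a|+1}d\{a,b\}. \tag{1.1}$$

The free Gerstenhaber algebra on a complex $M$ is $G(M)=\operatorname{Sym}(\epsilon\mathfrak l)$, where $\mathfrak l$ is the free Lie algebra on $M[-1]$. In particular, it is free as a commutative algebra.

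**1.2.** *Supersymmetric vertex algebras.* By this we mean a dg vertex algebra $W=\bigoplus_{w\ge0}W_w$, graded by *weight*, together with a derivation $d$ of degree 1 and weight 1, such that

$$\mathbf 1\in W_0,\qquad (W_i)_{(n)}W_j\subset W_{i+j-n-1},\qquad \delta W_w\subset W_w,\qquad d^2=[d,\delta]=0 .$$

We write $\partial$ for the translation operator.

Since weights are nonnegative, the Borcherds identity for elements of given weights has finitely many terms. Supersymmetric vertex algebras are therefore algebras over an operad coloured by weights. Hence they are preserved by lax symmetric monoidal functors, and their homotopy limits are computed weight by weight.

**Lemma 1.2.** *The operations $ab=a_{(-1)}b$ and $\{a,b\}=(da)_{(0)}b$ make $W_0$ a Gerstenhaber algebra. The Fourier components of the fields $a(z)$, $(da)(z)$, $a\in W_0$, satisfy the relations of the loop algebra of $\mathfrak l_{W_0}[\epsilon]$, with no central term.*

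**Proof.** Let $a,b\in W_0$. For reasons of weight, $a_{(n)}b=0$ for $n\ge0$, and $(da)_{(n)}b=0$ for $n\ge1$. The first fact makes $W_0$ commutative and associative. Since $d$ is a derivation of square zero,

$$(da)_{(n)}db=(-1)^{|a|+1}d\big((da)_{(n)}b\big).$$

This vanishes for $n\geq 1$ and is the second formula of (1.1) for $n=0$. The first formula of (1.1) follows by applying $d$ to $a_{(0)}b=0$ and using skew-symmetry. The Leibniz and Jacobi identities hold because $(da)_{(0)}$ is a derivation of all products and supercommutes with $d$. $\square$

**1.3.** *The free case.* Let $B=G(M)=\operatorname{Sym}(\epsilon\mathfrak l)$. Define $V(B)$ to be the level zero vacuum vertex algebra of $\mathfrak l[\epsilon]$, that is, the module over $\mathfrak l[\epsilon][t^{\pm1}]$ induced from the trivial module over $\mathfrak l[\epsilon][t]$. Give $\epsilon\mathfrak l$ weight 0 and $\mathfrak l$ weight 1. With $d=\partial/\partial\epsilon$, this is a supersymmetric vertex algebra, and $V(B)_0=B$.

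The derivation $-\epsilon\,\partial/\partial t$ of the loop algebra induces a second odd derivation $Q$ of $V(B)$, of degree $-1$ and weight 0. It satisfies

$$Q^2=[Q,\delta]=0,\qquad [Q,d]=\partial,\qquad Q|_B=0. \tag{1.2}$$

**Lemma 1.3.** *For every supersymmetric vertex algebra $W$, restriction to weight 0 is a bijection $\operatorname{Hom}(V(B),W)\to\operatorname{Hom}(B,W_0)$.*

**Proof.** Let $\varphi:B\to W_0$ be given. By Lemma 1.2, the assignment $a\mapsto\varphi(a)$, $da\mapsto d\varphi(a)$, $a\in\epsilon\mathfrak l$, respects the $n$-th products for $n\ge0$. It therefore extends uniquely to the vacuum algebra. The extension commutes with $d$ and $\delta$ because it does so on generators. $\square$

Thus $V(B)$ is functorial for *all* morphisms of free Gerstenhaber algebras, including nonlinear ones. These morphisms commute with $Q$, since by (1.2) they do so on $B$ and $dB$.

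The lemma also says that $V(G(M))$ is the free supersymmetric vertex algebra on $M$ placed in weight 0. Hence $V(G(M))_w$ is a Schur functor of $M$, meaning a functor of the form $\bigoplus_m(K(m)\otimes M^{\otimes m})_{S_m}$.

**1.4.** *Filtrations.* For a commutative algebra $A$, let $J(A)$ be the commutative algebra generated by symbols $\partial^ka$ and $\partial^kda$, $k\geq0$, subject to the requirement that

$$a\longmapsto\sum_{k\geq 0}\frac{t^k}{k!}\,(\partial^ka+\theta\,\partial^kda),\qquad|\theta|=-1,$$

be a homomorphism $A\to J(A)[[t]][\theta]$. The two symbols have weights $k$ and $k+1$. Write $J^p_w(A)$ for the part of weight $w$ involving $p$ letters $d$.

Vector fields in $t,\theta$ act on $J(A)$ by derivations which are natural in $A$ and supercommute with $\delta$. The fields $\partial_t$, $\partial_\theta$, $\theta\partial_t$ give operators $\partial,d,Q$. The fields $t\theta\partial_t$ and $t\partial_\theta$ give operators $h,h'$ with

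$$h(\partial^ka)=0,\quad h(\partial^kda)=k\,\partial^ka,\qquad h'(\partial^ka)=k\,\partial^{k-1}da,\quad h'(\partial^kda)=0.$$

Checking on generators, we find that on $J^p_w(A)$

$$[d,h]=w-p,\qquad [Q,h']=w,\qquad (h')^2=0. \tag{1.3}$$

For an $A$-module $N$, put

$$E(A,N)=\operatorname{Sym}_A\Big(\bigoplus_{k\ge1}(N\oplus N[-1])\Big),$$

with the $k$-th summand in weight $k$. Let $I\subset J(A)$ be the ideal of positive weight. For $k\ge1$, the maps $\partial^k$ and $\partial^{k-1}d$ are derivations $A\to I/I^2$. They define a natural map

$$E(A,\Omega^1_A)\longrightarrow\operatorname{gr}_IJ(A). \tag{1.4}$$

Call $A$ *smooth* if, forgetting $\delta$, it has the form $\operatorname{Sym}_RP$, where $R$ is an ordinary smooth algebra and $P$ is a locally free graded $R$-module. For such $A$ the map (1.4) is an isomorphism. Indeed, in local étale coordinates $x_i$, the algebra $J(A)$ is freely generated over $A$ by $\partial^kx_i$ and $\partial^{k-1}dx_i$, $k\ge1$.

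Now let $B=\operatorname{Sym}(\epsilon\mathfrak l)$ be free. Let $F_pV(B)$ be the span of the monomials containing at most $p$ Fourier components of fields from $\mathfrak l$. We have $F_{-1}=0$ and $F_wV(B)_w=V(B)_w$.

**Lemma 1.4.** *The filtration $F$ is preserved by all morphisms of free Gerstenhaber algebras. There is an isomorphism $\operatorname{gr}^FV(B)=J(B)$, natural for all such morphisms and compatible with $\partial,d,Q$.*

**Proof.** Multiply the bracket of $\mathfrak l$ by a variable $\hbar$. The resulting vacuum algebra is graded if $\epsilon\mathfrak l$ is counted as 0, and $\mathfrak l$ and $\hbar$ as 1. By the PBW theorem, it is the Rees algebra of $F$, and its reduction modulo $\hbar$ is

$$\operatorname{Sym}(\mathbb C[\partial]\otimes\mathfrak l[\epsilon])=J(B).$$

In particular, $F$ is compatible with all products, $dF_p\subset F_{p+1}$, and $QF_p\subset F_{p-1}$.

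Given $\varphi:B\to B'$, the map $V(\varphi)$ sends $\epsilon\mathfrak l$ into $B'\subset F_0$, and $\mathfrak l$ into $dB'\subset F_1$. So it is filtered. Its associated graded map is a homomorphism extending $\varphi$ and commuting with $\partial$ and $d$. Hence it equals $J(\varphi)$. $\square$

**1.5.** *The envelope and the derived envelope.* Let $A$ be any Gerstenhaber algebra, and let $B_\bullet\to A$, $B_n=G^{n+1}(A)$, be its bar resolution. On underlying complexes, the augmentation is a simplicial homotopy equivalence. By 1.3, $V(B_\bullet)$ is a simplicial supersymmetric vertex algebra. Put

$$V(A)=\pi_0V(B_\bullet),\qquad \mathbf V(A)=|V(B_\bullet)|,$$

where $|\ |$ denotes the direct sum total complex of normalized chains. Both functors $\pi_0$ and $|\ |$ are lax symmetric monoidal, the second through the shuffle map. We obtain a natural morphism of supersymmetric vertex algebras $\mathbf V(A)\to V(A)$, compatible with $Q$ and $F$.

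Let $\mathbb L_A$ be the cotangent complex of the commutative algebra $A$. In $E(A,\mathbb L_A)$, symmetric powers are understood to be derived.

**Theorem 1.5.**

(i) *$V(A)_0=A$, and $V$ is left adjoint to the functor $W\mapsto W_0$.*

(ii) *$\mathbf V$ preserves quasi-isomorphisms, and $\mathbf V(A)_0\to A$ is a quasi-isomorphism.*

(iii) *$\mathbf V(A)_w$ has a natural finite filtration whose associated graded complex is naturally equivalent to $E(A,\mathbb L_A)_w$.*

**Proof.** (i) We have $V(A)_0=\pi_0B_\bullet=A$. A morphism $V(A)\to W$ is a morphism $V(B_0)\to W$ whose two pullbacks to $V(B_1)$ agree. By Lemma 1.3, this is a morphism $B_0\to W_0$ whose two pullbacks to $B_1$ agree, that is, a morphism $A\to W_0$.

(ii) Each $V(B_n)_w$ is a Schur functor of the complex $A$. In characteristic zero such functors preserve quasi-isomorphisms, and so does $|\ |$. The second assertion says that $B_\bullet$ resolves $A$.

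(iii) Refine $F$ by the $I$-adic filtration of $\operatorname{gr}^F$. The result is finite in each weight. By Lemma 1.4 and (1.4), its associated graded complex is $|E(B_\bullet,\Omega^1_{B_\bullet})_w|$.

Each $B_n$ is the symmetric algebra of a complex, so $E(B_n,\Omega^1_{B_n})$ represents $E(B_n,\mathbb L_{B_n})$. The functor $A\mapsto(A,\mathbb L_A)$ commutes with geometric realizations, as do derived tensor products and symmetric powers. Since $|B_\bullet|\simeq A$, the assertion follows. $\square$

**1.6.** *The PBW theorem.*

**Theorem 1.6.** *If the Gerstenhaber algebra $A$ is smooth, then $\operatorname{gr}^FV(A)=J(A)$. If, moreover, the module $P$ in $A=\operatorname{Sym}_RP$ lies in negative degrees, then $\mathbf V(A)\to V(A)$ is a quasi-isomorphism.*

**Proof.** For the first assertion we may forget $\delta$. Regard $B_\bullet$ as a simplicial resolution by free commutative algebras in the category of graded vector spaces. In that category $A$ has cotangent complex $\Omega^1_A$, a locally free module in simplicial degree zero. As in the preceding proof,

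$$E(B_\bullet,\Omega^1_{B_\bullet})\longrightarrow E(A,\Omega^1_A)$$

is then a simplicial weak equivalence. By (1.4), so is $J(B_\bullet)\to J(A)$.

Induction on $p$ now shows that $F_pV(B_\bullet)$ has no higher homotopy groups, and that

$$0\to\pi_0F_{p-1}V(B_\bullet)\to\pi_0F_pV(B_\bullet)\to J^p(A)\to0$$

is exact. This proves the first assertion.

Restore $\delta$. For the refined filtrations, the associated graded map of $\mathbf V(A)\to V(A)$ is $E(A,\mathbb L_A)\to E(A,\Omega^1_A)$. If $P$ lies in negative degrees, then locally $A$ is obtained from the smooth algebra $R$ by attaching cells. So $\Omega^1_A$ is a K-flat model of $\mathbb L_A$, and this map is a quasi-isomorphism. $\square$

## § 2. Gluing

**2.1.** *The local models.* In étale coordinates, $\Omega^{ch}_U$ is generated by functions of the coordinates $b^i$ and by fields $a_i,\phi^i,\psi_i$. The conformal weights and fermionic charges of $b^i,a_i,\phi^i,\psi_i$ are, respectively,

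$$(0,0),\quad(1,0),\quad(0,1),\quad(1,-1).$$

Both gradings are defined globally, as is the chiral de Rham differential $d$, which up to sign sends $b^i$ to $\phi^i$ and $\psi_i$ to $a_i$ [MSV].

Take the fermionic charge as the degree, and the *sum* of conformal weight and fermionic charge as the weight. Then $b^i,\psi_i$ have weight 0 and $a_i,\phi^i$ have weight 1. For any function $f$ on $U$,

$$\Omega^{ch}_{U,f}=\big(\Omega^{ch}_U,\ \delta=(df)_{(0)}\big)$$

is a sheaf of supersymmetric vertex algebras. Its weight 0 part is the algebra $\mathcal A_{U,f}$ of polyvector fields, with the Schouten bracket and the differential $\{f,\cdot\}$. This is the structure sheaf of the derived critical locus $\operatorname{Crit}f$.

**Lemma 2.1.** *The natural map $V(\mathcal A_{U,f})\to\Omega^{ch}_{U,f}$ is an isomorphism, and $\mathbf V(\mathcal A_{U,f})\to\Omega^{ch}_{U,f}$ is a quasi-isomorphism.*

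**Proof.** By Theorem 1.6, each weight component of $V(\mathcal A_{U,f})$ has a finite filtration with quasi-coherent quotients. So we may work on an affine open set with étale coordinates. Filter $\Omega^{ch}_U$ by the number of Fourier components of $a_i$ and $\phi^i$. The associated graded algebra is freely generated over $\mathcal A_{U,f}$ by

$$\partial^kb^i,\quad\partial^k\psi_i,\quad\partial^{k-1}\phi^i,\quad\partial^{k-1}a_i\qquad(k\ge1).$$

It is therefore $J(\mathcal A_{U,f})$, and both assertions follow from Theorem 1.6. $\square$

**2.2.** *The sheaf $\mathcal D^{ch}_X$.* Derived stacks are assumed locally of finite presentation over $\mathbb C$. On a derived Deligne–Mumford stack, a *sheaf* of algebras means a functor on the small affine étale site, satisfying descent, with values in the $\infty$-category obtained by inverting quasi-isomorphisms. We use two published results.

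**(A)** ([Me], [CPTVV], [Pr]) A $(-1)$-shifted Poisson structure on a derived Deligne–Mumford stack $X$ is a lift of $\mathcal O_X$ to a sheaf of Gerstenhaber algebras. The space of nondegenerate such structures is equivalent to the space of $(-1)$-shifted symplectic forms, compatibly with étale maps. On $\operatorname{Crit}f$, the standard form corresponds to the Schouten bracket.

**(B)** ([BBJ]) A $(-1)$-shifted symplectic derived scheme is Zariski locally equivalent, with its form, to some $\operatorname{Crit}f$. Hence the same holds étale locally for Deligne–Mumford stacks.

In the symplectic case $\mathbb L_X[-1]\simeq\mathbb T_X$, so $E(\mathcal O_X,\mathbb L_X)_w$ is the perfect complex $\mathcal E_w$ defined by

$$\bigoplus_{w\geq0} q^w\,\mathcal E_w=\bigotimes_{k\ge1}\operatorname{Sym}_{q^k}(\mathbb L_X\oplus\mathbb T_X). \tag{2.1}$$

This is the usual associated graded object of a sheaf of chiral differential operators, which explains our notation.

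**Theorem 2.2.** *Let $X$ be a $(-1)$-shifted symplectic derived Deligne–Mumford stack. There is a sheaf $\mathcal D^{ch}_X$ of supersymmetric vertex algebras with the following properties.*

(i) *Its weight 0 part is the sheaf of Gerstenhaber algebras $\mathcal O_X$.*

(ii) *On every symplectic étale chart $\operatorname{Crit}f\to X$, it is equivalent to $\Omega^{ch}_{U,f}$.*

(iii) *Its weight $w$ part has a finite filtration with associated graded complex $\mathcal E_w$.*

*Moreover, $\mathcal W\mapsto\mathcal W_0$ is an equivalence from the $\infty$-category of sheaves of supersymmetric vertex algebras locally of the form $\Omega^{ch}_{U,f}$ to that of sheaves of Gerstenhaber algebras locally of the form $\mathcal A_{U,f}$. In particular, a sheaf which is locally of the form $\Omega^{ch}_{U,f}$ and is equipped with an identification (i) is unique up to a contractible space of choices.*

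**Proof.** 1) *Existence.* By (A), $\mathcal O_X$ is a sheaf of Gerstenhaber algebras. By Theorem 1.5(ii), $\mathbf V$ induces a functor of $\infty$-categories. For $S\to X$ affine étale, put

$$\mathcal D^{ch}_X(S)=\mathbf V(\mathcal O_X(S)).$$

Theorem 1.5 gives (i) and (iii). Perfect complexes satisfy descent, and so do finite extensions of presheaves satisfying descent. Thus $\mathcal D^{ch}_X$ is a sheaf.

On a chart, (A) identifies $\mathcal O_X$ with $\mathcal A_{U,f}$ as a sheaf of Gerstenhaber algebras. Here we identify sheaves on $\operatorname{Crit}f$ with their direct images on $U$. Applying $\mathbf V$ and Lemma 2.1 gives (ii). By (B), such charts cover $X$.

2) *Uniqueness.* There are natural transformations

$$\mathbf V(\mathcal A)_0\to\mathcal A,\qquad \mathbf V(\mathcal W_0)\to V(\mathcal W_0)\to\mathcal W.$$

The first is always an equivalence. The second composite is a natural transformation between functors preserving quasi-isomorphisms. It is an equivalence for $\Omega^{ch}_{U,f}$ by Lemma 2.1, hence for every sheaf locally equivalent to one of these. So $\mathbf V$ and $\mathcal W\mapsto\mathcal W_0$ are mutually inverse on the stated $\infty$-categories. $\square$

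By (A) and (B), a sheaf locally of the form $\mathcal A_{U,f}$ is the same thing as a $(-1)$-shifted symplectic derived structure. So to give such a structure is exactly to give a gluing of the vertex algebras $\Omega^{ch}_{U,f}$.

**Corollary 2.2.** *$H^*(X,\mathcal D^{ch}_X)$ is a supersymmetric vertex algebra whose weight 0 part is $H^*(X,\mathcal O_X)$. If $X$ is proper, every weight component is finite dimensional.*

**Proof.** Hypercohomology is a homotopy limit of supersymmetric vertex algebras, which gives the first assertion. By (B), $\mathcal O_X$ has bounded coherent cohomology when $X$ is proper. So does the perfect complex $\mathcal E_w$. Now apply (iii). $\square$

**2.3.** *Artin stacks.* Let $n$ be odd. In 1.1–1.5 we may take $|\epsilon|=|\theta|=n$. The bracket and $d$ then have degree $-n$, and $N[-1]$ becomes $N[n]$. No sign changes, since only the parity of $n$ enters.

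We quote the formal localization theorem in the following form.

**(C)** ([CPTVV], §§2.4, 3.1, 3.2) For a derived Artin stack $X$ there are a cocomplete stable $\mathbb C$-linear symmetric monoidal $\infty$-category $\mathcal M$, a commutative algebra $\mathcal P$ in $\mathcal M$, and an exact symmetric monoidal functor $N\mapsto\widetilde N$ from perfect complexes on $X$ to $\mathcal P$-modules, such that

$$R\mathrm{Hom}_{\mathcal M}(1,\widetilde N)\simeq R\Gamma(X,N),\qquad \widetilde{\mathbb L}_X\simeq\mathbb L_{\mathcal P}.$$

An $n$-shifted symplectic form on $X$ determines a Poisson bracket of degree $-n$ on $\mathcal P$. In the notation of that paper, $\mathcal P=\mathcal P_X(\infty)$ and $\mathcal M$ is the category of $\mathbb D_{X_{DR}}(\infty)$-modules.

**Theorem 2.3.** *Let $X$ be a derived Artin stack with an $n$-shifted symplectic form, $n$ odd. There is a canonical supersymmetric vertex algebra $\mathbf V(X)$ whose weight 0 part is $R\Gamma(X,\mathcal O_X)$ and whose weight $w$ part has a finite filtration with associated graded complex $R\Gamma(X,\mathcal E_w)$.*

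**Proof.** The terms $V(G^{m+1}(A))_w$ of the simplicial object in 1.5 are Schur functors of $A$, and so are the steps of their filtrations. The vertex operations, simplicial maps, and identifications of Lemma 1.4 and (1.4) are built from morphisms of Schur functors and the structure map $G(A)\to A$.

The construction therefore applies to $\mathcal P$ in $\mathcal M$. It gives a supersymmetric vertex algebra $\mathbf V(\mathcal P)$ in $\mathcal M$. The proof of Theorem 1.5(iii) identifies its associated graded object in weight $w$ with

$$E(\mathcal P,\mathbb L_{\mathcal P})_w\simeq\widetilde{\mathcal E}_w,$$

where we used $\mathbb L_X[n]\simeq\mathbb T_X$. Apply the exact lax symmetric monoidal functor $R\mathrm{Hom}_{\mathcal M}(1,-)$. $\square$

By [PTVV], this applies to the stack of perfect complexes on any smooth projective Calabi–Yau variety of odd dimension. It also applies to the stack of local systems with reductive structure group on any closed oriented manifold of odd dimension.

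## § 3. The two differentials

**3.1.** The derivations $d$ and $Q$ and the filtration $F$ are natural, so they are all defined on $\mathcal D^{ch}_X$. Put $C_w=R\Gamma(X,\mathcal D^{ch}_{X,w})$, and write $\delta$ for its total differential.

**Theorem 3.1.** *Let $X$ be a separated $(-1)$-shifted symplectic derived scheme of finite type.*

(i) *The cohomology of $\big(\prod_wC_w,\ \delta+d\big)$ is the singular cohomology $H^*(X(\mathbb C),\mathbb C)$.*

(ii) *Let $|u|=2$. The cohomology of $\big(\bigoplus_wC_w((u)),\ \delta+uQ\big)$ is $H^*(X,\mathcal O_X)((u))$.*

Part (i) extends the theorem of [MSV] that the chiral de Rham complex computes ordinary cohomology. Part (ii) extends Theorem 2.4 of [MS], see 4.1. In the proofs, $\mathcal J^p_w$ denotes $R\Gamma(X,\operatorname{gr}^F_p\mathcal D^{ch}_{X,w})$. The natural operators $h,h'$ act on these complexes, and (1.3) holds.

**3.2.** *Proof of (i).* The subcomplexes

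$$\Phi^s=\prod_wF_{w-s}C_w,\qquad s\ge0,$$

are stable under $\delta+d$. They form a complete decreasing filtration, with

$$\Phi^s/\Phi^{s+1}=\prod_p\mathcal J^p_{p+s}.$$

For $s>0$, this quotient is contracted by $h/s$, by (1.3). So the whole complex is quasi-isomorphic to $\prod_p\mathcal J^p_p$.

Now $J^p_p(B)$ is the space of $p$-forms on $B$, and $d$ acts as the de Rham differential. Hence $\prod_p\mathcal J^p_p$ is the Hodge-completed derived de Rham complex of $X$. This complex depends only on $X_{red}$ and computes singular cohomology, see [Bh] and [CPTVV, §2]. $\square$

**3.3.** *Proof of (ii).* On $C_0$ we have $Q=0$. It remains to show that $C_w((u))$ is acyclic for $w>0$.

By (1.3), there is a natural splitting of complexes

$$\mathcal J^p_w=K^p\oplus K'^{\,p},\qquad K=\operatorname{Im}Q,\quad K'=\operatorname{Im}h',$$

and $Q:K'^{\,p}\to K^{p-1}$ is an isomorphism of degree $-1$. These complexes have bounded cohomology, being summands of finite extensions of hypercohomology complexes of perfect complexes on $X$.

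Let $F'_p\subset F_pC_w$ be the preimage of $K'^{\,p}$. Since $QF_p\subset F_{p-1}\subset F'_p$, this is a finite filtration stable under $\delta$ and $Q$. There are exact sequences

$$0\to K^{p-1}\to F'_p/F'_{p-1}\to K'^{\,p}\to0,$$

and $Q$ acts as zero on both outer terms. For the differential $\delta+uQ$, the connecting map is

$$uQ+\beta:\ H^*(K'^{\,p})((u))\longrightarrow H^*(K^{p-1})((u)),$$

where $\beta$ is the connecting map for $\delta$. The operator $Q^{-1}\beta$ raises degree by 2 on the bounded graded space $H^*(K'^{\,p})$, so it is nilpotent. Thus $uQ+\beta$ is invertible, and every quotient $(F'_p/F'_{p-1})((u))$ is acyclic. $\square$

## § 4. Quantum cohomology and the elliptic genus

**4.1.** *The toric case.* We use the notation of [MS, §4]. The part of $V_{L,\phi}$ generated by the oscillators and the elements $e^\alpha$, $\alpha\in L_A$, is the chiral de Rham complex of the torus $\operatorname{Spec}\mathbb C[L_A]$. This is formula (2.39) of [MS] with the two lattices interchanged.

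Under this identification, the conformal weight of [MS] is our weight and $Q_0$ is our $Q$. Borisov's differential is

$$D=(df)_{(0)},\qquad f=\sum_je^{\xi_j}.$$

So this part of the deformed algebra is $R\Gamma(\operatorname{Crit}f,\mathcal D^{ch})$. When the critical points are isolated, $H^*(\operatorname{Crit}f,\mathcal O)$ is Batyrev's ring, and Theorem 3.1(ii) recovers it as the cohomology of $D+Q_0$.

For $\mathbb P^N$, the critical points are nondegenerate. Then $\mathbb L=0$, and Theorem 2.2(iii) shows that all positive weights disappear, in agreement with Theorem 2.5A of [MS].

**4.2.** *The character.* Let $X$ be a projective $(-1)$-shifted symplectic derived scheme with a linearized action of a torus $T$. Assume that the sheaf of Gerstenhaber algebras $\mathcal O_X$ is equivariant, with the bracket having character $\kappa^{-1}$. On an equivariant chart, this says that $f$ has character $\kappa$.

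Assign the character $\kappa^{-1}$ to $d$. Then all the constructions of §1 are equivariant, and so is the equivalence $\mathbb L_X[-1]\otimes\kappa^{-1}\simeq\mathbb T_X$. Put

$$\vartheta(x)=\prod_{k\ge0}(1-q^kx)(1-q^{k+1}x^{-1}).$$

**Theorem 4.2.** *The $T$-equivariant supercharacter of $H^*(X,\mathcal D^{ch}_X)$ is*

$$\sum_wq^w\,\chi_T(X,\mathcal D^{ch}_{X,w})=\chi_T\Big(X,\ \bigotimes_{k\ge1}\operatorname{Sym}_{q^k}(\mathbb L_X\oplus\mathbb T_X)\Big). \tag{4.1}$$

*Suppose the fixed points $p$ are isolated and $[\mathbb L_X|_p]=\sum_i(x_{p,i}-\kappa/x_{p,i})$, with none of these characters trivial. Then (4.1) equals*

$$\sum_p\prod_i\frac{\vartheta(\kappa/x_{p,i})}{\vartheta(x_{p,i})}. \tag{4.2}$$

**Proof.** Formula (4.1) follows from Theorem 2.2(iii). For (4.2), apply virtual localization [FG]. A pair $x-\kappa/x$ contributes $(1-\kappa/x)/(1-x)$ through the structure sheaf. Through the $k$-th symmetric algebra it contributes

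$$\frac{(1-q^k\kappa/x)(1-q^kx/\kappa)}{(1-q^kx)(1-q^k/x)}.$$

The product of these factors is $\vartheta(\kappa/x)/\vartheta(x)$. $\square$

**Remarks.** (i) Let $X=T^*[-1]Y$, with $Y$ smooth and $\kappa$ scaling the fibres. Then $\mathcal D^{ch}_X=\Omega^{ch}_Y$, and the substitution $\kappa=q/y$ turns (4.1) into the elliptic genus of $Y$, up to a power of $y$. In general, the elliptic Donaldson–Thomas invariants of [FMR] differ from sums of the form (4.2) by a twist with a square root of $\det\mathbb L_X$.

(ii) We have not constructed a module realizing that twist, so the perverse sheaf of [BBDJS] is not recovered here. Nor have we constructed a global Virasoro element. For our weight grading it is obstructed by $c_1(Y)$ already when $X=T^*[-1]Y$. Finally, $\mathcal D^{ch}_X$, like $\Omega^{ch}_Y$, contains no corrections from rational curves in $X$.
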